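\documentclass[a4paper,10pt,reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[a4paper,margin=3cm]{geometry}
\usepackage{amssymb}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\allowdisplaybreaks
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Law}{\mathrm{Law}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\TV}{\mathrm{TV}}
\newcommand{\Hel}{\mathrm{Hellinger}}
\newcommand{\Kul}{\mathrm{Kullback}}
\newcommand{\Was}{\mathrm{Wasserstein}}
\newcommand{\Fis}{\mathrm{Fisher}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
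\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\rms}[1]{[\![#1]\!]}

\title{Universal cutoff profile for Dyson processes in non-convex potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
  We consider the Dyson process, the Langevin dynamics of $n$ particles on the
  line with logarithmic repulsion, for any $\beta>0$ and a confining potential
  which need not be quadratic, or even convex. We assume that the equilibrium
  measure is regular with one cut, and that the effective potential has no
  critical point outside this cut. We prove that a cutoff occurs at time
  $\log(n)/\lambda$ in total variation, Hellinger distance and relative
  entropy, and at half this time in Wasserstein distance. Here $\lambda$ is the
  lowest eigenvalue of an explicit nonlocal operator. The critical time depends
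  on $\beta$ and on the potential, but the profile is universal. More
  generally, from any bounded initial configuration, the distance to
  equilibrium at times of order $\log(n)$ is asymptotically an explicit
  function of the excess energy of the mean-field limit. For superquadratic
  potentials we also show that the spectral gap converges to $\lambda$, and
  that a logarithmic Sobolev inequality holds uniformly in $n$. The proofs use
  neither exact solvability nor non-negative curvature.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction and main results}

Take a sequence of ergodic Markov processes $X^n$ with invariant laws $P_n$,
and a way $\dist$ of comparing probability measures. There is a \emph{cutoff}
at time $c_n$ if $\dist(\Law(X^n_t)\mid P_n)$, maximized over a given set of
initial conditions, tends to its largest possible value for $t=(1-\eps)c_n$ and
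to zero for $t=(1+\eps)c_n$, whatever $\eps\in(0,1)$. One then wants to know
$c_n$, and the \emph{profile}, that is, the limiting shape of the transition.

The phenomenon was discovered for card shuffles \cite{AD}, and was established
for Brownian motion on compact groups and symmetric spaces in \cite{SC,Mel}.
Boursier, Chafa\"i and Labb\'e \cite{BCL} proved it for the Dyson process in a
quadratic potential, at a time which does not depend on the strength $\beta$ of
the interaction. Their proof rests on an explicit eigenfunction and on optimal
functional inequalities. They point out that these are lost already for the
potential $x^2/2+x^4$, and ask what happens for other potentials
\cite[Sec.~2.8]{BCL}.

Two lines of work have followed. The critical time has been found for further
models with an explicit first eigenfunction: diffusions whose spectral gap
equals their curvature, by Chafa\"i and Fathi \cite{CF}, and the Laguerre and
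Jacobi versions of the Dyson process, by Chan-Ashing \cite{CA1,CA2}. On the
other hand, Salez \cite{Sal} proved that a non-negatively curved diffusion has
a cutoff as soon as its mixing time is much larger than its relaxation time.
This criterion concerns convex potentials, and gives neither the critical time
nor the profile. To our knowledge the critical time was unknown for $x^2/2+x^4$,
and the existence of a cutoff was unknown for every non-convex potential.

We determine the critical time and the profile for a class of potentials which
contains all smooth strongly convex ones, and the quartic double well up to its
phase transition.

\subsection{Distances}

For probability measures on $\R^n$ we use the normalizations of \cite{BCL}.
Thus $\TV$ and $\Hel$ take values in $[0,1]$, $\Kul$ is the relative entropy,
$\Was$ is the transportation distance of order $2$ for the Euclidean norm
$|\cdot|$, and
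$\Fis(\Pi\mid P)=\int|\nabla\log\frac{\dd\Pi}{\dd P}|^2\dd\Pi$. For measures on
$\R$ we write $W_2$ instead of $\Was$.

Throughout, $\dist$ stands for $\TV$, $\Hel$ or $\Kul$. Each of them is
contracted by Markov kernels, and is jointly lower semicontinuous for weak
convergence. For $H\in[0,\infty)$ we set
\begin{equation}\label{eq:Psi}
  \Psi(H):=\dist\bigl(\mathcal N(\sqrt{2H},1)\mid\mathcal N(0,1)\bigr)
  =\begin{cases}
    \mathrm{erf}(\sqrt H/2)&\text{if }\dist=\TV,\\
    (1-\e^{-H/4})^{1/2}&\text{if }\dist=\Hel,\\
    H&\text{if }\dist=\Kul.
  \end{cases}
\end{equation}
The limit $\Psi(\infty)$ is the maximal value of $\dist$.

\subsection{The Dyson process and its equilibrium}

Fix $\beta>0$ and $V:\R\to\R$. Let $D_n=\{x\in\R^n:x_1<\dots<x_n\}$. The Dyson
process is the solution in $\overline D_n$ of
\begin{equation}\label{eq:SDE}
  X^n_0=x^n_0,\qquad
  \dd X^n_t=\sqrt{\tfrac2n}\,\dd B_t+F(X^n_t)\dd t,\qquad
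  F_i(x)=-V'(x_i)+\frac\beta n\sum_{j\ne i}\frac1{x_i-x_j}.
\end{equation}
Its reversible law is the $\beta$-ensemble $P_n^\beta$, with density
proportional to $\e^{-n^2U(x)}$ on $D_n$, where
\[
  U(x)=\frac1n\sum_iV(x_i)-\frac\beta{n^2}\sum_{i>j}\log(x_i-x_j).
\]
Well-posedness is recalled in Appendix~\ref{ap:convex}. We write
$L_x=\frac1n\sum_i\delta_{x_i}$ and $S^n_R=\overline D_n\cap[-R,R]^n$, and we
denote divided differences by $v[x,y]=(v(x)-v(y))/(x-y)$. The \emph{equilibrium
measure} $\mu$ is the unique minimizer, among probability measures on $\R$, of
\[
  \cE(\nu)=\nu(V)-\frac\beta2\iint\log|x-y|\,\nu(\dd x)\nu(\dd y).
\]
The following assumption is in force in the whole paper.

\medskip
\noindent\textbf{Assumption (H).} \emph{The potential $V$ is $C^\infty$ and
$\liminf_{|x|\to\infty}V''(x)>0$. The support of $\mu$ is an interval
$I=[a_-,a_+]$, and}
\[
  M(x):=\frac1\pi\int_I\frac{V'[x,y]}{\sqrt{(y-a_-)(a_+-y)}}\,\dd y>0
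  \quad\text{\emph{for all} }x\in\R.
\]

By the classical one-cut formulas \cite[Ch.~11]{PS}, $\mu$ has density
$\frac1{\pi\beta}M(x)\sqrt{(x-a_-)(a_+-x)}$, and
\begin{equation}\label{eq:EL}
  V'(x)-\beta\,\mathrm{p.v.}\!\int\frac{\mu(\dd y)}{x-y}
  =\begin{cases}
    0&\text{if }x\in I,\\
    \pm M(x)\sqrt{(x-a_-)(x-a_+)}&\text{if }\pm(x-a_\pm)>0.
  \end{cases}
\end{equation}
The left-hand side is the derivative of the effective potential. So (H) says
that $\mu$ is one-cut regular, and that a particle placed outside $I$ is pushed
back towards $I$. If $V$ is convex, the second sentence of (H) follows from the
first. The double well $V(x)=x^4/4-\kappa x^2/2$ satisfies (H) exactly when
$\kappa<\sqrt{2\beta}$, and the support splits for $\kappa>\sqrt{2\beta}$.

We call $V$ \emph{superquadratic} if $1/V'$ is integrable near $\pm\infty$.
This holds for every confining polynomial of degree at least four.

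\subsection{Mean-field limit and its linearization}

For a compactly supported probability measure $\nu$, let $(\nu_t)_{t\ge0}$ be
the solution of the McKean--Vlasov equation
\begin{equation}\label{eq:MKV}
  \nu_0=\nu,\qquad
  \partial_t\nu_t(f)=\cF(\nu_t,f)
  :=-\nu_t(V'f')+\frac\beta2\iint f'[x,y]\,\nu_t(\dd x)\nu_t(\dd y),
  \qquad f\in C^\infty(\R).
\end{equation}
There is exactly one solution whose support remains bounded, see
Lemma~\ref{le:approx} and Section~\ref{se:fluct}. Small displacements of $\mu$
are governed by the operator
\begin{equation}\label{eq:L}
  \cL v(s)=V''(s)v(s)
  +\beta\,\mathrm{p.v.}\!\int\frac{v(s)-v(s')}{(s-s')^2}\,\mu(\dd s'),
  \qquad s\in I.
\end{equation}
Whatever the sign of $V''$, its eigenvalues in $L^2(\mu)$ satisfy
$0<\lambda_1<\lambda_2\le\cdots$, see Lemma~\ref{le:spec}. With
$s_\vartheta=\frac{a_++a_-}2+\frac{a_+-a_-}2\cos\vartheta$, the first one is
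\begin{equation}\label{eq:lambda}
  \lambda:=\lambda_1=\min_{g\ne0}
  \frac{\sum_{k\ge1}k\,g_k^2}
  {\frac2\pi\int_0^\pi\bigl(\sum_{k\ge1}g_k\sin k\vartheta\bigr)^2
   M(s_\vartheta)^{-1}\dd\vartheta}
  \in\bigl[\min_IM,\max_IM\bigr].
\end{equation}

\subsection{Cutoff in a general potential}

\begin{theorem}[Critical time and profile]\label{th:profile}
  There is a real functional $\cA$ on compactly supported probability measures,
  strictly increasing for the stochastic order, with
  $|\cA(\nu)|=\lim_{t\to\infty}\e^{\lambda t}W_2(\nu_t,\mu)$, such that for all
  $R>0$ and $s\in\R$, as $n\to\infty$ and uniformly in $x^n_0\in S^n_R$,
  \begin{align*}
    \dist\bigl(\Law(X^n_{\log(n)/\lambda+s})\mid P_n^\beta\bigr)
    &=\Psi\Bigl(\frac\lambda2\,\cA(L_{x^n_0})^2\e^{-2\lambda s}\Bigr)+o(1),\\
    \Was\bigl(\Law(X^n_{\log(n)/(2\lambda)+s}),P_n^\beta\bigr)
    &=|\cA(L_{x^n_0})|\,\e^{-\lambda s}+o(1).
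  \end{align*}
\end{theorem}

By strict monotonicity, $\cA$ vanishes on at most one translate of any given
measure. For the same reason,
$\cA_R:=\max(\cA(\delta_R),-\cA(\delta_{-R}))$ is positive for all $R>0$.

\begin{corollary}[Cutoff from the worst initial condition]\label{co:worst}
  For all $R>0$ and $s\in\R$,
  \begin{equation}\label{eq:worst}
    \lim_{n\to\infty}\sup_{x^n_0\in S^n_R}
    \dist\bigl(\Law(X^n_{\log(n)/\lambda+s})\mid P_n^\beta\bigr)
    =\Psi\Bigl(\frac\lambda2\,\cA_R^2\,\e^{-2\lambda s}\Bigr).
  \end{equation}
  Over $S^n_R$ there is a cutoff at time $\log(n)/\lambda$ for $\TV$, $\Hel$ and
  $\Kul$, and at time $\log(n)/(2\lambda)$ for $\Was$. If $V$ is
  superquadratic, then $\cA_\infty:=\sup_R\cA_R$ is finite, and
  \eqref{eq:worst} holds for $\TV$ with $R=\infty$, that is, over the whole
  state space.
\end{corollary}

Theorem~\ref{th:profile} and Corollary~\ref{co:worst} are proved in
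Section~\ref{ss:profile}. For $V(x)=x^2/2$ we have $M=1$ and $\lambda=1$, and
we recover the critical times of \cite{BCL}.

\subsection{Arbitrary pointwise initial conditions}

When $\cA$ vanishes, for instance by symmetry, the process mixes earlier. The
next theorem, from which the previous results are deduced, covers this case as
well. Given $x^n_0$, let $(\nu^n_t)$ solve \eqref{eq:MKV} with
$\nu^n_0=L_{x^n_0}$, and define the deterministic quantity
\[
  H_n(t)=n^2\bigl(\cE(\nu^n_t)-\cE(\mu)\bigr).
\]

\begin{theorem}[Distance to equilibrium from the mean-field energy]\label{th:main}
  Let $R>0$ and $x^n_0\in S^n_R$, and suppose that $\liminf t_n/\log(n)>0$. If
  $H_n(t_n)\to H\in[0,\infty]$, then
  \[
    \lim_{n\to\infty}\dist\bigl(\Law(X^n_{t_n})\mid P_n^\beta\bigr)=\Psi(H).
  \]
  If $t_n=O(\log n)$, then
  $\Was(\Law(X^n_{t_n}),P_n^\beta)
  =(1+o(1))\sqrt n\,W_2(\nu^n_{t_n},\mu)+o(n^{-1/2})$.
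\end{theorem}

\begin{corollary}[Cutoff from a given initial condition]\label{co:point}
  Let $x^n_0\in S^n_R$ and $c_n=\inf\{t\ge1:H_n(t)\le1\}$. Then
  $c_n=O(\log n)$, and the following holds.
  \begin{itemize}
  \item If $\liminf c_n/\log(n)>0$, there is a cutoff at time $c_n$ with a
    window of order one. More precisely, every subsequence has a further
    subsequence along which, for some finitely supported probability vector
    $(w_j)$ and all $s\in\R$,
    \[
      \dist\bigl(\Law(X^n_{c_n+s})\mid P_n^\beta\bigr)
      \longrightarrow\Psi\Bigl(\sum_jw_j\e^{-2\lambda_js}\Bigr).
    \]
  \item If $c_n=o(\log n)$, then
    $\dist(\Law(X^n_{\delta\log n})\mid P_n^\beta)\to0$ for every $\delta>0$.
  \end{itemize}
\end{corollary}

Theorem~\ref{th:main} and Corollary~\ref{co:point} are proved in
Section~\ref{ss:main}.

\subsection{Functional inequalities}

When $\inf V''>0$, the spectral gap is at least $\inf V''$, and a logarithmic
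Sobolev inequality holds with the corresponding constant \cite{CL}. We identify
the limit of the gap, and we remove the convexity.

\begin{theorem}[Spectral gap and logarithmic Sobolev inequality]\label{th:gap}
  Suppose that $V$ is superquadratic. Then the spectral gap of \eqref{eq:SDE}
  converges to $\lambda$ as $n\to\infty$. Moreover there is a constant $C$ such
  that, for all large $n$ and all probability measures $\Pi$ on $D_n$,
  \[
    \Kul(\Pi\mid P_n^\beta)\le\frac Cn\,\Fis(\Pi\mid P_n^\beta).
  \]
\end{theorem}

Theorem~\ref{th:gap} is proved in Section~\ref{se:gap}.

\subsection{Structure of the paper}
\begin{itemize}
\item Section~\ref{se:comments} discusses the method, examples and open problems.
\item Section~\ref{se:spec} studies $\cL$, and shows that $U$ is convex near equilibrium.
\item Section~\ref{se:macro} shows that the process reaches this region and stays there.
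\item Section~\ref{se:fluct} compares the process with \eqref{eq:MKV} at precision $1/n$.
\item Section~\ref{se:coupling} describes its difference with a stationary copy at precision $o(1/n)$.
\item Sections~\ref{se:cutoff} and~\ref{se:gap} contain the proofs of the main results.
\item Appendix~\ref{ap:convex}, which does not depend on these sections, collects comparison estimates.
\end{itemize}

\section{Additional comments and open problems}\label{se:comments}

\subsection{About the results and proofs}

We drive the process $X$ and a stationary copy $Y$ with the same Brownian
motion. The core of the paper is Proposition~\ref{pr:key}. It says that, around
the mixing time, $X_t$ is obtained from $Y_t$ by moving all the particles along
one smooth \emph{deterministic} vector field of size $1/n$, up to an error
$o(1/n)$ per particle. Such an error is erased by the noise in a short time,
and such a displacement acts on $P_n^\beta$ like a Gaussian shift. No local law
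or optimal rigidity estimate is needed. There are three main ingredients.

The first is that $U$ is convex on a fixed neighborhood of equilibrium for the
uniform norm, where its Hessian is almost bounded below by $\cL$ on any finite
number of modes (Lemma~\ref{le:hess}). That the repulsion can compensate for a
non-convex $V$ is the idea behind the convexification of Bourgade, Erd\H{o}s
and Yau \cite{BEY}.

The second is that the dynamics reaches this neighborhood in bounded time
(Proposition~\ref{pr:det}). Convergence of \eqref{eq:MKV} to $\mu$ was known
for convex potentials \cite{LLX} and for the one-cut quartic double well
\cite{DGM}, and it can fail for deep wells \cite{BS}. As in \cite{DGM} we go
through the uniqueness of stationary measures, which we obtain from a maximum
principle. Comparison principles for Dyson dynamics are used in
\cite{BCL,BDLL}.

The third is an energy estimate in a negative Sobolev space, which gives the
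mean-field limit at the optimal rate from arbitrary initial data
(Proposition~\ref{pr:fluct}). Dynamical fluctuations for convex potentials were
studied in \cite{Unt}.

Several other ideas are borrowed. Lambert, Ledoux and Webb \cite{LLW} used the
eigenfunctions of the linearized operator as approximate eigenfunctions of the
generator, to study fluctuations at equilibrium, and Lemma~\ref{le:spec} is
close to their analysis. Lemma~\ref{le:squeeze} is a version of the squeezing
property of dissipative equations \cite{Tem}. Lemma~\ref{le:shift} is the
change of variables behind the central limit theorem for $\beta$-ensembles
\cite{Joh,BLS}. Lemma~\ref{le:harnack} is the coupling of \cite{ATW}, and the
passage from Wasserstein to entropy cutoff by regularization appears in
\cite{CF}. For the passage from Wasserstein contraction to functional
inequalities, see \cite{CG}. Finally, Theorem~\ref{th:profile} has the same
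form as the profile of Barrera and Jara \cite{BJ} for small noise in fixed
dimension.

\subsection{Dependence on $\beta$}

For $V(x)=x^4/4-\kappa x^2/2$ with $\kappa<\sqrt{2\beta}$, one finds
\[
  I=[-a,a],\qquad \tfrac38a^4-\tfrac\kappa2a^2=\beta,\qquad
  M(x)=x^2+\tfrac{a^2}2-\kappa .
\]
For $\kappa=0$, formula \eqref{eq:lambda} shows that $\lambda$ is proportional
to $\sqrt\beta$. So the independence of $\beta$ found in \cite{BCL} does not
extend to other potentials. What extends is the profile, up to an affine change
of time. For $\kappa>0$ the curvature is negative for every $n$, as one sees by
translating a configuration concentrated near the origin. As
$\kappa\uparrow\sqrt{2\beta}$, we have $M(0)\to0$, and the choice
$g=(1,0,\dots)$ in \eqref{eq:lambda} gives $\lambda\to0$.

For $V(x)=x^2/2+x^4$ one finds $a^2+3a^4=2\beta$ and $M(x)=1+2a^2+4x^2$. Hence
$\lambda\ge1+2a^2$, and the curvature, which equals $1$, does not give the
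right critical time.

\subsection{Open problems}

We do not describe the distance to equilibrium at times $o(\log n)$. We do not
treat the critical potentials, for which $M\ge0$ has a zero, nor those with
several cuts or with a trap outside the support, for which one expects
metastability. For the planar log-gas, uniform Poincar\'e inequalities are now
available \cite{Cha,BL}, but the energy has no local convexity and our method
does not apply.

\section{Spectral analysis and local convexity}\label{se:spec}

\subsection{Notation}

Fix $K\ge0$ such that $V''\ge-K$. We may and do assume that $R\ge R_0+2$, with
$R_0$ as in Appendix~\ref{ap:convex}. Positive constants $c,C$ may depend on
$V,\beta,R$ and on parameters which have been fixed, but not on the number of
particles, the time, or the initial condition in $S^n_R$. An event holds
\emph{with overwhelming probability} if its complement has probability
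$O(n^{-k})$ for all $k$, with the same uniformity. A \emph{noiseless
trajectory} is a solution of $\dot x_t=F(x_t)$.

We write $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ for the scalar product and
norm of $L^2(\mu)$, and $\|\cdot\|_p$ for the norm of $L^p(\mu)$. Cut $I$ into
$n$ consecutive intervals of mass $1/n$, called \emph{cells}. We identify
$u\in\R^n$ with the function equal to $u_i$ on the $i$-th cell, so that
$|u|=\sqrt n\,\|u\|$. For this scalar product the gradient of $U$ is $-F$, and
its Hessian at $x\in D_n$ is
\[
  Q_x(u)=\frac1n\sum_iV''(x_i)u_i^2
  +\frac\beta{n^2}\sum_{i<j}\frac{(u_i-u_j)^2}{(x_i-x_j)^2}.
\]
Its continuous counterpart is
\[
  Q(u)=\int V''u^2\dd\mu+\frac\beta2\iint u[s,s']^2\mu(\dd s)\mu(\dd s')
  \in(-\infty,+\infty],\qquad u\in L^2(\mu).
\]

Let $T_\nu$ be the non-decreasing map which pushes $\mu$ to $\nu$. Then
$T_\mu=\id$, $T_{L_x}=x$ and $W_2(\nu,\nu')=\|T_\nu-T_{\nu'}\|$. We write
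$\nu\in B_\eps$ if $\|T_\nu-\id\|_\infty\le\eps$, and $x\in B_\eps$ if
$L_x\in B_\eps$. Measures in $B_\eps$ are supported in
$I_\eps=[a_--\eps,a_++\eps]$. The configurations of $D_n$ which lie in $B_\eps$
form a convex set, which is empty unless $1/n\le C\eps$.

For $v:\R\to\R$ and $x\in\R^n$ we write $v(x)=(v(x_i))_i$. For a probability
measure $\sigma$ we set
\[
  \Xi_\sigma v=V'v-\beta\int v[\,\cdot\,,y]\,\sigma(\dd y).
\]

\subsection{The linearized operator}

\begin{lemma}[Spectrum]\label{le:spec}
  There is an orthonormal basis $(\phi_j)_{j\ge1}$ of $L^2(\mu)$, with
  $\phi_j\in C^\infty(I)$ and $\cL\phi_j=\lambda_j\phi_j$, such that:
  \begin{enumerate}
  \item $j\min_IM\le\lambda_j\le j\max_IM$, and \eqref{eq:lambda} holds;
  \item $\|\phi_j\|_{C^k(I)}\le C_kj^{C_k}$ and
    $|\langle v,\phi_j\rangle|\le C_kj^{-k}\|v\|_{C^k(I)}$ for all $k$ and all
    smooth $v$;
  \item $Q(u)\ge\sum_j\lambda_j\langle u,\phi_j\rangle^2$ for all
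    $u\in L^2(\mu)$, with equality for finite combinations of the $\phi_j$;
  \item $\lambda_1<\lambda_2$ and $\min_I\phi_1>0$.
  \end{enumerate}
\end{lemma}

\begin{proof}
  We have
  $\frac{v(s)-v(s')}{(s-s')^2}=\frac{v'(s)}{s-s'}-\partial_sv[s,s']$. With
  \eqref{eq:EL}, this gives on $I$
  \begin{equation}\label{eq:LXi}
    \cL v=(\Xi_\mu v)',\qquad
    \Xi_\mu v(s)=\beta\,\mathrm{p.v.}\!\int\frac{v(s')}{s-s'}\,\mu(\dd s').
  \end{equation}
  The Chebyshev polynomials satisfy
  $\frac1\pi\mathrm{p.v.}\!\int_{-1}^1\frac{\mathsf U_{k-1}(y)\sqrt{1-y^2}}{x-y}\dd y=\mathsf T_k(x)$
  and $\mathsf T_k'=k\mathsf U_{k-1}$. Hence $\cL v=kMv$ when
  $(Mv)(s_\vartheta)=\sin(k\vartheta)/\sin\vartheta$.

  Put $\tilde v(\vartheta)=v(s_\vartheta)\sin\vartheta$. The $C^l$ norm of
  $\mathsf U_k$ on $[-1,1]$ grows polynomially in $k$. So $v\mapsto\tilde v$ is
  a bijection from $C^\infty(I)$ onto the smooth odd $2\pi$-periodic functions,
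  and each $C^l$ norm of $v$ is bounded by a Sobolev norm of $\tilde v$. It
  maps the norm of $L^2(\mu)$ to a multiple of that of $L^2(M\dd\vartheta)$,
  and $\cL$ to $|D|M$, where $|D|\sin k\vartheta=k\sin k\vartheta$. The inverse
  $M^{-1}|D|^{-1}$ is compact, self-adjoint and positive definite. This yields
  the basis, and (1) is the min-max principle written for $M\tilde v$. The
  relations $\tilde\phi_j=\lambda_jM^{-1}|D|^{-1}\tilde\phi_j$ and
  $\langle v,\phi_j\rangle=\lambda_j^{-k}\langle\cL^kv,\phi_j\rangle$ give (2).

  If $Q(u)<\infty$ and $v$ is smooth, then $Q(u,v)=\langle u,\cL v\rangle$. To
  see this, restrict the double integral to $|s-s'|>r$ and use its symmetry.
  The truncated integrals in \eqref{eq:L} converge boundedly as $r\to0$,
  because the density of $\mu$ is H\"older on $\R$. Now (3) is Bessel's
  inequality for the non-negative form $Q+K\|\cdot\|^2$.

  Let $\phi$ be an eigenfunction for $\lambda_1$. Since $Q(|\phi|)\le Q(\phi)$,
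  (3) shows that $|\phi|$ is one too, so it is smooth. If it vanished at
  $s\in I$, then \eqref{eq:L} would give $\cL|\phi|(s)<0$, a contradiction.
  Thus no eigenfunction for $\lambda_1$ has a zero in $I$, which implies (4).
\end{proof}

Let $f_j$ be the primitive of $\phi_j$ with $\mu(f_j)=0$. We extend it to a
smooth function supported in $I_1$, by a linear extension operator which is
bounded in every $C^k$ norm \cite{See}, and we set $\phi_j=f_j'$ on $\R$.

\begin{lemma}[Approximate eigenfunctions]\label{le:modes}
  For all probability measures $\nu,\nu'$ and all $j$, there is a smooth
  function $g$, with $\|g\|_{C^k(\R)}\le C_kj^{C_k}$ for all $k$, such that
  \[
    \cF(\nu,f_j)-\cF(\nu',f_j)=-\lambda_j(\nu-\nu')(f_j)-(\nu-\nu')(g).
  \]
  If $\nu,\nu'\in B_\eps$, then moreover
  $\|g\|_{C^k(I_\eps)}\le C_kj^{C_k}\eps$.
\end{lemma}

\begin{proof}
  The left-hand side equals $-(\nu-\nu')(\Xi_\sigma\phi_j)$ with
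  $\sigma=(\nu+\nu')/2$. By \eqref{eq:LXi}, $\Xi_\mu\phi_j-\lambda_jf_j$ is
  equal to a constant $b_j$ on $I$. Take
  \[
    g=(\Xi_\mu\phi_j-\lambda_jf_j-b_j)
    -\beta\int\phi_j[\,\cdot\,,y]\,(\sigma-\mu)(\dd y).
  \]
  Since $\phi_j[x,y]=\int_0^1\phi_j'(rx+(1-r)y)\dd r$, the first bound follows
  from Lemma~\ref{le:spec}(2). For the second one, the first term vanishes on
  $I$ with all its derivatives, and $|(\sigma-\mu)(\psi)|\le\eps\sup|\psi'|$
  for every smooth $\psi$.
\end{proof}

\subsection{The Hessian near equilibrium}

\begin{lemma}[Local convexity with sharp constants]\label{le:hess}
  For all $J\ge0$ and $\theta>0$ there is $\eps>0$ such that, for all $n$, all
  $x\in D_n$ in $B_\eps$ and all $u\in\R^n$,
  \[
    Q_x(u)\ge\sum_{j\le J}\lambda_j\langle u,\phi_j\rangle^2
    +\lambda_{J+1}\Bigl(\|u\|^2-\sum_{j\le J}\langle u,\phi_j\rangle^2\Bigr)
    -\theta\|u\|^2.
  \]
\end{lemma}

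\begin{proof}
  If $x\in B_\eps$ with $\eps\le1$, then $|x(s)-x(s')|\le|s-s'|+2\eps$, and so
  \begin{equation}\label{eq:Qeps}
    Q_x(u)\ge\int V''u^2\dd\mu
    +\frac\beta2\iint\frac{(u(s)-u(s'))^2}{(|s-s'|+2\eps)^2}\mu(\dd s)\mu(\dd s')
    -C\eps\|u\|^2.
  \end{equation}
  Suppose that the lemma fails along a sequence $\eps\to0$, with functions
  $u_\eps$ of norm one. Then the double integral in \eqref{eq:Qeps} stays
  bounded. Cut $I$ into intervals of equal length $\ell$, and let $\pi_\ell$ be
  the orthogonal projection on the functions which are constant on each of
  them. Each of these intervals has mass at least $c\ell^{3/2}$. Keeping only
  the pairs $(s,s')$ which lie in a common interval, we get for $\eps\le\ell$
  \[
    \ell^{3/2}\ell^{-2}\|u_\eps-\pi_\ell u_\eps\|^2\le C.
  \]
  Since $\ell$ is arbitrarily small and $\pi_\ell$ has finite rank, a
  subsequence of $(u_\eps)$ converges in $L^2(\mu)$ and almost everywhere to
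  some $u$. By Fatou's lemma, $Q(u)\le\liminf Q_{x_\eps}(u_\eps)$. This
  contradicts Lemma~\ref{le:spec}(3).
\end{proof}

Since $\langle u,F(y+u)-F(y)\rangle=-\int_0^1Q_{y+ru}(u)\dd r$, the case $J=0$
shows that two solutions driven by the same noise approach each other at rate
at least $\lambda-\theta$, as long as both stay in $B_\eps$.

\section{Convergence at the macroscopic scale}\label{se:macro}

\begin{lemma}[Uniqueness of the stationary measure]\label{le:unique}
  Let $\nu$ be a compactly supported probability measure such that
  $\cF(\nu,f)=0$ for all smooth $f$. Then $\nu=\mu$.
\end{lemma}

\begin{proof}
  Let $G_\nu(z)=\int(z-s)^{-1}\nu(\dd s)$ for $z=x+\ii y$ with $y>0$. The
  choice $f'(s)=(z-s)^{-1}$ gives
  \[
    \bigl(V'(x)-\beta G_\nu(z)\bigr)^2
    =V'(x)^2-2\beta\int\frac{V'(x)-V'(s)}{z-s}\,\nu(\dd s).
  \]
  The integrand is bounded when $z$ is. So $G_\nu$ is bounded, and $\nu$ has no
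  atom. By dominated convergence, the right-hand side extends continuously to
  $y=0$, where it is real. Then $G_\nu$ extends continuously too: this is clear
  at zeros of the right-hand side, and elsewhere it follows from the
  connectedness of half-discs. Thus $\nu$ has the continuous density
  $-\Im G_\nu/\pi$. Where this density is positive, $V'-\beta G_\nu$ is not
  real but its square is, so it is purely imaginary. By continuity,
  \begin{equation}\label{eq:ELnu}
    V'=\beta\,\Re G_\nu\quad\text{on the support of }\nu.
  \end{equation}

  The function $w(z)=\Im\int\log(z-s)\,(\nu-\mu)(\dd s)$ is harmonic in the
  upper half-plane, is $C^1$ up to the boundary, and vanishes at infinity. On
  the real line,
  \[
    w(x)=\pi\,(\nu-\mu)((x,\infty)),\qquad
    \partial_yw=\Re G_\nu-\Re G_\mu.
  \]
  Suppose that $\max w>0$, and let $x_0$ be the largest real maximizer. It
  belongs to the support of $\nu$, for otherwise $w$ would be non-decreasing
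  near $x_0$. Hopf's lemma gives $\partial_yw(x_0)<0$, so that
  $V'(x_0)<\beta\,\Re G_\mu(x_0)$ by \eqref{eq:ELnu}. By \eqref{eq:EL} and (H),
  this forces $x_0<a_-$. But then $w(x_0)=\pi(\nu((x_0,\infty))-1)\le0$, a
  contradiction. Hence $w\le0$. By reflection $w\ge0$, and so $\nu=\mu$.
\end{proof}

We fix a minimizer $x^{*n}$ of $U$ on $D_n$. It is a constant noiseless
trajectory, and it lies in $S^n_R$ by Lemma~\ref{le:box}.

\begin{proposition}[Noiseless dynamics]\label{pr:det}
  Every noiseless trajectory started in $S^n_R$ satisfies
  \[
    \|x_t-\id\|_\infty\le C(\e^{-ct}+n^{-c}),\qquad t\ge0.
  \]
  Consequently $\nu_t\in B_{C\e^{-ct}}$ for every $\nu$ supported in $[-R,R]$.
\end{proposition}

\begin{proof}
  The second claim follows from the first one and Lemma~\ref{le:approx}(3).
  Recall from Lemma~\ref{le:box} that $x_t$ stays in $S^n_{R+1}$.

  \emph{Step 1: $\|x_t-\id\|\to0$ as $\min(n,t)\to\infty$, uniformly.} Take
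  trajectories with $n\to\infty$, and times $t_n\to\infty$. By
  Lemma~\ref{le:energy}(2) there are $s_n\le t_n$ with $\|F(x_{s_n})\|\to0$.
  Since $\langle F(x),f'(x)\rangle=\cF(L_x,f)+O(1/n)$, Lemma~\ref{le:unique}
  shows that $L_{x_{s_n}}\to\mu$. By Lemma~\ref{le:energy}(1),
  $U(x_{t_n})\le U(x_{s_n})\to\cE(\mu)$, and every limit point $\nu$ of
  $L_{x_{t_n}}$ satisfies $\cE(\nu)\le\cE(\mu)$. So $\nu=\mu$.

  \emph{Step 2: there is $T$ such that, if $\|x_{t'}-\id\|\le d$ for all
  $t'\in[t,t+T]$, then $\|x_{t+T}-\id\|_\infty\le Cd^{1/6}$.} We may assume that
  $d$ is small. Note that $d\ge c/n$, because $\mu$ has a bounded density. By
  symmetry it is enough to bound $x_{t+T}-\id$ from above.

  Let $x$ be non-decreasing with $\|x-\id\|\le d$, and let
  $s\in I':=[a_-,a_+-\sqrt d]$. Integrating over $[s,s+\sqrt d]$, which has mass
  at least $cd^{3/4}$, we get $(x(s)-s-\sqrt d)_+^2\,d^{3/4}\le Cd^2$. Hence
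  \begin{equation}\label{eq:bulk}
    x(s)\le s+C\sqrt d\quad\text{for }s\in I'.
  \end{equation}
  Call \emph{upper particles} those whose cell is not contained in $I'$. Their
  number is $k\le Cn\sqrt d$. Let $\eps=d^{1/6}$. By \eqref{eq:bulk}, the
  repulsion exerted by the other particles at a point $y\ge a_++\eps$ is at most
  \[
    \beta\int\frac{\mu(\dd s)}{y-s-C\sqrt d}
    \le\beta\int\frac{\mu(\dd s)}{y-s}+C\eps.
  \]
  By \eqref{eq:EL} and (H), the sum of this repulsion and of $-V'(y)$ is at
  most $-2c_0\sqrt{y-a_+}+C\eps$ for $y\in[a_++\eps,R+3]$, with some $c_0>0$.

  We compare the upper particles with the $k$ points $r+\eps\zeta_i$, where
  $\zeta$ is as in \eqref{eq:hermite}. Here $r$ starts from $R+2$ at time $t$,
  solves $\dot r=-c_0\sqrt{r-a_+}$ until it reaches $a_++\eps$, and then stays
  there. This takes a time at most $T:=2\sqrt{R+2-a_+}/c_0$. Consider the first
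  time at which an upper particle meets its comparison point. The other upper
  particles lie below theirs, so their total force on it is at most
  $4\beta k/(n\eps)\le C\eps$. Its velocity is then at most
  $-2c_0\sqrt{r-a_+}+C\eps<-c_0\sqrt{r-a_+}$, which is impossible at a first
  meeting time. So all the particles are below $a_++2\eps$ at time $t+T$.
  Together with \eqref{eq:bulk}, this proves Step~2.

  \emph{Step 3: rates.} Take $\eps$ from Lemma~\ref{le:hess} with $J=0$ and
  $\theta=\lambda/2$. By Steps 1 and 2, $x_t$ and $x^{*n}$ lie in $B_\eps$ once
  $n$ and $t$ exceed some constant. Hence $\|x_t-x^{*n}\|\le C\e^{-\lambda t/2}$
  for large $n$. Apply this to the system of $kn$ particles started with $k$
  particles at each point of $x^{*n}$. With Lemma~\ref{le:approx}(2), it gives
  \[
    \|x^{*n}-x^{*kn}\|\le\e^{Kt}\sqrt{\beta t/n}+C\e^{-\lambda t/2}.
  \]
  Let $k\to\infty$, using Step~1, and take for $t$ a small multiple of
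  $\log n$. We get $\|x^{*n}-\id\|\le Cn^{-c}$. Thus
  $\|x_t-\id\|\le C(\e^{-\lambda t/2}+n^{-c})$, and Step~2 concludes. For
  bounded $n$ or $t$ there is nothing to prove.
\end{proof}

\begin{corollary}[Localization of the process]\label{co:loc}
  Fix $\delta\in(0,1)$. There are $c,C$ such that, if $X_0\in S^n_R$, then with
  overwhelming probability $X_t\in B_{C\e^{-ct}}$ for all
  $t\le\delta^{-1}\log n$.
\end{corollary}

\begin{proof}
  Let $\tau=\log(n)/(16(K+1))$. By Lemma~\ref{le:approx}(1), with overwhelming
  probability $X$ stays within uniform distance $n^{-1/4}$ of the noiseless
  trajectory on $[0,2\tau]$. So it satisfies the bound of
  Proposition~\ref{pr:det} on this interval, with other constants. In
  particular $X_t\in B_{Cn^{-c}}$ on $[\tau,2\tau]$, and $X_\tau\in S^n_R$. We
  restart at the times $\tau,2\tau,\dots$, a bounded number of times. Finally,
  $n^{-c}\le\e^{-c\delta t}$ for $t\le\delta^{-1}\log n$.
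\end{proof}

\section{Mean-field limit at the scale of fluctuations}\label{se:fluct}

For smooth $f$, It\^o's formula reads
\begin{equation}\label{eq:ito}
  \dd L_{X_t}(f)=\cF(L_{X_t},f)\dd t+\frac{2-\beta}{2n}L_{X_t}(f'')\dd t
  +\frac{\sqrt2}{n^{3/2}}\sum_if'(X^i_t)\dd B^i_t.
\end{equation}
The martingale has quadratic variation $2n^{-2}L_{X_t}(|f'|^2)\dd t$. For a
noiseless trajectory, the martingale is absent and $2-\beta$ is replaced by
$-\beta$.

\begin{proposition}[Optimal rate up to logarithmic times]\label{pr:fluct}
  Fix $\delta\in(0,1)$ and $f\in C_c^\infty(\R)$. Let $X_0\in S^n_R$,
  $\nu=L_{X_0}$ and $Y\sim P_n^\beta$. Then
  \[
    \sup_{t\le\delta^{-1}\log n}\E|L_{X_t}(f)-\nu_t(f)|^2\le\frac C{n^2}
    \quad\text{and}\quad
    \E|L_Y(f)-\mu(f)|^2\le\frac C{n^2}.
  \]
\end{proposition}

\begin{proof}
  Let $\omega_t=L_{X_t}-\nu_t$ and $\hat\omega(\xi)=\omega(\e^{\ii\xi\,\cdot})$.
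  Set $\|\omega\|_{-k}^2=\int|\hat\omega(\xi)|^2(1+\xi^2)^{-k}\dd\xi$, which is
  bounded by a constant for $k\ge1$. All times are at most $\delta^{-1}\log n$.

  \emph{Step 1: $\E\|\omega_t\|_{-3}^2\le Cn^{-2}\e^{Ct}$.} By
  Corollary~\ref{co:loc}, we may stop the process when a particle leaves a
  large fixed interval, and replace $V'$ by a function $W\in C_c^\infty(\R)$
  equal to $V'$ on this interval. With $\sigma=(L_{X_t}+\nu_t)/2$,
  \begin{equation}\label{eq:diffF}
    \cF(L_{X_t},f)-\cF(\nu_t,f)
    =-\omega_t(Wf')+\beta\iint f'[x,y]\,\omega_t(\dd x)\sigma(\dd y).
  \end{equation}
  We apply It\^o's formula to $|\hat\omega_t(\xi)|^2$ and integrate against
  $w(\xi)=(1+\xi^2)^{-3}$. The last two terms of \eqref{eq:ito} contribute at
  most $C(n^{-1}\|\omega_t\|_{-3}+n^{-2})$ to the drift.

  Let $g=(1-\partial^2)^{-3}\omega_t\in H^5(\R)$. The first term of
  \eqref{eq:diffF} contributes a constant multiple of
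  \[
    \omega_t(Wg')=\sum_{l=0}^3\binom3l\int g^{(l)}(Wg')^{(l)}\dd x.
  \]
  This is $O(\|g\|_{H^3}^2)=O(\|\omega_t\|_{-3}^2)$, because
  $\int Wg^{(3)}g^{(4)}=-\frac12\int W'(g^{(3)})^2$.

  For the second term, note that if $f(x)=\e^{\ii\xi x}$, then
  $f'[x,y]=-\xi\,\e^{\ii\xi y}\int_0^\xi\e^{\ii r(x-y)}\dd r$. Put
  $\Gamma_y(\xi)=\int_0^\xi\e^{-\ii ry}\hat\omega_t(r)\dd r$. The contribution is
  \[
    -\beta\iint\xi w(\xi)\,\partial_\xi|\Gamma_y(\xi)|^2\dd\xi\,\sigma(\dd y)
    =\beta\iint\frac{1-5\xi^2}{(1+\xi^2)^4}|\Gamma_y(\xi)|^2\dd\xi\,\sigma(\dd y).
  \]
  There is no boundary term, since $|\Gamma_y(\xi)|\le2|\xi|$. The integrand is
  non-positive for $|\xi|\ge1$, and $|\Gamma_y(\xi)|\le C\|\omega_t\|_{-3}$ for
  $|\xi|\le1$. So this contribution is at most $C\|\omega_t\|^2_{-3}$, whatever
  $\sigma$. Since $\omega_0=0$, Gr\"onwall's lemma ends Step~1. The same
  computation proves uniqueness for \eqref{eq:MKV}.

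  \emph{Step 2: trading derivatives for growth.} By Proposition~\ref{pr:det}
  and Corollary~\ref{co:loc}, there is $c_1>0$ such that, with overwhelming
  probability, $\nu_t$ and $X_t$ lie in $B_{\eps_t}$ at all times, where
  $\eps_t=C\e^{-c_1t}$. On this event, extending functions from $I_{\eps_t}$ to
  $\R$ gives
  \begin{equation}\label{eq:dual}
    |\omega_t(g)|\le C_k\|g\|_{C^k(I_{\eps_t})}\|\omega_t\|_{-k}.
  \end{equation}
  Outside this event we use $|\omega_t(g)|\le2\sup|g|$. Suppose that
  \begin{equation}\label{eq:boot}
    \E\|\omega_t\|_{-k}^2\le Cn^{-2}\e^{2\gamma t}
  \end{equation}
  for some $k$ and $\gamma\ge0$, and let $\gamma'=(\gamma-c_1)_+$. By
  \eqref{eq:ito} and Lemma~\ref{le:modes},
  \[
    \dd\omega_t(f_j)=-\lambda_j\omega_t(f_j)\dd t-\omega_t(g_t)\dd t
    +O(j^C/n)\dd t+\dd\cM_t,\qquad \dd\langle\cM\rangle_t\le Cj^Cn^{-2}\dd t.
  \]
  Moreover $\E|\omega_t(g_t)|^2\le Cj^Cn^{-2}\e^{2\gamma't}$, by
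  Lemma~\ref{le:modes}, \eqref{eq:dual} and \eqref{eq:boot}. As
  $\lambda_j\ge\lambda>0$, variation of constants yields
  $\E|\omega_t(f_j)|^2\le Cj^Cn^{-2}\e^{2\gamma't}$.

  Any $f$ which is bounded with all its derivatives can be written
  \[
    f=\mu(f)+\sum_j\langle f',\phi_j\rangle f_j+r,\qquad r=0\text{ on }I.
  \]
  By Lemma~\ref{le:spec}(2), $\|r\|_{C^{k+1}(\R)}\le C\|f\|_{C^l(\R)}$ for $l$
  large enough, so that $\|r\|_{C^k(I_{\eps_t})}\le C\eps_t\|f\|_{C^l(\R)}$.
  Using Lemma~\ref{le:spec}(2) again to sum over $j$, we get for $l$ large enough
  \[
    \E|\omega_t(f)|^2\le C\|f\|_{C^l(\R)}^2\,n^{-2}\e^{2\gamma't}.
  \]
  The choice $f(x)=\e^{\ii\xi x}$ shows that \eqref{eq:boot} holds with
  $(l+1,\gamma')$ in place of $(k,\gamma)$. Starting from Step~1, we reach
  $\gamma=0$ after finitely many iterations. This is the first claim.

  For the second claim, start the process from $P_n^\beta$. By
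  Lemma~\ref{le:box}(3), it starts in $S^n_R$ with overwhelming probability.
  Apply the first claim conditionally, at a time $t=C\log n$ so large that
  $W_2(\nu_t,\mu)\le1/n$ by Proposition~\ref{pr:det}.
\end{proof}

\section{Parallel coupling with the equilibrium}\label{se:coupling}

A \emph{parallel pair} $(X,Y)$ consists either of two solutions of
\eqref{eq:SDE} with the same Brownian motion and square integrable initial
conditions, or of two noiseless trajectories. The number of particles is
arbitrary. Fix $J\ge1$ with $\lambda_J<\lambda_{J+1}$, and set
\[
  u_t=X_t-Y_t,\qquad p_j(t)=L_{X_t}(f_j)-L_{Y_t}(f_j),\qquad
  p=(p_j)_{j\le J},\qquad \Lambda=\mathrm{diag}(\lambda_j)_{j\le J}.
\]
From now on, sums over $j$ run over $j\le J$. Given $\eps<1$, let $\chi_t=\eps$
if $X_t,Y_t\in B_\eps$, and $\chi_t=1$ otherwise. The inverse of the number of
particles is then $O(\chi_t)$. Taylor's formula, \eqref{eq:ito} and
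Lemma~\ref{le:modes} give
\begin{gather}
  |p_j(t)-\langle u_t,\phi_j\rangle|\le C\chi_t\|u_t\|_1,\label{eq:p1}\\
  \dd p_j=-\lambda_jp_j\dd t+O(\chi_t\|u_t\|_1)\dd t+\dd\cM^j_t,\qquad
  \dd\langle\cM^j\rangle_t\le C\chi_t^2\|u_t\|^2\dd t.\label{eq:p2}
\end{gather}

\begin{lemma}[Squeezing]\label{le:squeeze}
  For every $\eta\in(0,1)$ there are $\eps,C>0$ such that, for every parallel
  pair and all $t\ge t_0\ge0$,
  \[
    \E\Bigl\|u_t-\sum_jp_j(t)\phi_j\Bigr\|^2
    \le3\eta\,\E|p(t)|^2
    +2\e^{-(\lambda_J+\lambda_{J+1})(t-t_0)}\E\|u_{t_0}\|^2
    +C\sup_{s\in[t_0,t]}\E\bigl[\|u_s\|^2\mathbf 1_{\chi_s=1}\bigr].
  \]
\end{lemma}

\begin{proof}
  Let $\theta=\eta(\lambda_{J+1}-\lambda_J)/3$. The path $u$ is absolutely
  continuous, with $\dot u=F(X)-F(Y)$. Suppose that $\chi_t=\eps$, with $\eps$
  small enough. By Lemma~\ref{le:hess} and \eqref{eq:p1},
  \[
    \partial_t\|u\|^2\le-2\sum_j\lambda_jp_j^2
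    -2\lambda_{J+1}(\|u\|^2-|p|^2)+\theta\|u\|^2.
  \]
  By \eqref{eq:p2}, the drift of $|p|^2$ is at least
  $-2\sum_j\lambda_jp_j^2-\theta\|u\|^2$. So the drift of
  $Z=\|u\|^2-(1+\eta)|p|^2$ is at most
  \[
    -2\lambda_{J+1}(Z+\eta|p|^2)+2\eta\lambda_J|p|^2
    +3\theta\bigl(Z+(1+\eta)|p|^2\bigr)\le-(2\lambda_{J+1}-3\theta)Z.
  \]
  When $\chi_t=1$, the same bound holds with an extra term $C\|u\|^2$, since
  $\partial_t\|u\|^2\le2K\|u\|^2$ and $|p|\le C\|u\|$. We have
  $2\lambda_{J+1}-3\theta\ge\lambda_J+\lambda_{J+1}$ and $Z\le\|u\|^2$.
  Denoting by $b$ the supremum in the statement, we deduce that
  \[
    \E\|u_t\|^2\le(1+\eta)\E|p(t)|^2
    +\e^{-(\lambda_J+\lambda_{J+1})(t-t_0)}\E\|u_{t_0}\|^2+Cb.
  \]
  Finally, \eqref{eq:p1} gives
  $\|u-\sum_jp_j\phi_j\|^2\le(1+C\chi_t)\|u\|^2-|p|^2$, and we may assume that
  $C\eps\le\eta$ for this last constant.
\end{proof}

\begin{proposition}[The difference is a deterministic displacement]\label{pr:key}
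  Fix $\delta\in(0,1)$ and $J$ such that $8/\delta\le\lambda_J<\lambda_{J+1}$.
  Let $(X,Y)$ be a parallel pair of solutions of \eqref{eq:SDE}, with
  $X_0\in S^n_R$ and $Y_0\sim P_n^\beta$. Let $\nu=L_{X_0}$ and
  \[
    m_j(t)=\nu_t(f_j),\qquad v_t=\sum_jm_j(t)\phi_j,\qquad
    \rho_t=|m(t)|+\frac1n.
  \]
  Then for each fixed $h\ge0$, uniformly in $X_0$ and in
  $t\in[\delta\log n,\delta^{-1}\log n]$,
  \begin{gather}
    m(t-h)=\e^{h\Lambda}m(t)+o(\rho_t),\qquad
    W_2(\nu_t,\mu)=|m(t)|+o(\rho_t),\label{eq:k1}\\
    \E|p(t)-m(t)|^2+\E\|X_t-Y_t-v_t(Y_t)\|^2=o(\rho_t^2),\label{eq:k2}\\
    \cE(\nu_t)-\cE(\mu)=\frac12\sum_j\lambda_jm_j(t)^2+o(\rho_t^2).\label{eq:k3}
  \end{gather}
\end{proposition}

\begin{proof}
  Besides $(X,Y)$, we consider the noiseless pair $(x_t,x^{*kn})$, where $x_0$
  has $k$ particles at each point of $X_0$. For this pair, $u_t\to T_{\nu_t}-\id$
  and $p(t)\to m(t)$ as $k\to\infty$. All the estimates below are uniform in
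  $k$. We write $\rms{\cdot}$ for the root mean square of the norm of a random
  vector.

  \emph{Step 1: estimates valid for both pairs.} Let $t_0=\frac\delta2\log n$.
  By Proposition~\ref{pr:det}, Corollary~\ref{co:loc} and
  Lemma~\ref{le:box}(3), both pairs lie in $B_{Cn^{-c}}$ on
  $[t_0,\delta^{-1}\log n]$ with overwhelming probability. Since
  $\|u_s\|\le\e^{Ks}\|u_0\|$ and $\E\|u_0\|^4\le C$, the complementary event
  contributes less than any power of $1/n$ to $\E\|u_s\|^2$. As $\eta$ is
  arbitrary, Lemma~\ref{le:squeeze} gives
  \begin{equation}\label{eq:s1}
    \rms{u_t-\textstyle\sum_jp_j(t)\phi_j}=o(\rms{p(t)}+1/n)
    \quad\text{for }t\in[\tfrac{3\delta}4\log n,\delta^{-1}\log n].
  \end{equation}
  Now let $t\ge\delta\log n$. Integrating \eqref{eq:p2} over $[t-h,t]$, and
  using \eqref{eq:lip} and \eqref{eq:s1}, we get
  \[
    \rms{p(t)-\e^{-h\Lambda}p(t-h)}=o(\rms{u_{t-h}}+1/n)=o(\rms{p(t-h)}+1/n).
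  \]
  The matrix $\e^{-h\Lambda}$ is fixed and invertible. Therefore
  \begin{equation}\label{eq:s2}
    \rms{u_{t-h}}=O(\rms{p(t)}+1/n),\qquad
    \rms{p(t)-\e^{-h\Lambda}p(t-h)}=o(\rms{p(t)}+1/n).
  \end{equation}
  For the noiseless pair, \eqref{eq:s1} and \eqref{eq:s2} give \eqref{eq:k1} as
  $k\to\infty$.

  \emph{Step 2: the random pair.} Recall that $\mu(f_j)=0$. By
  Proposition~\ref{pr:fluct}, $\rms{p(t-h)-m(t-h)}\le C/n$, with $C$
  independent of $h$. With \eqref{eq:s2} and \eqref{eq:k1}, this gives
  \[
    \rms{p(t)-m(t)}\le C\e^{-\lambda h}/n+o(\rms{p(t)-m(t)}+\rho_t).
  \]
  Letting $n\to\infty$ and then $h\to\infty$, we obtain
  $\rms{p(t)-m(t)}=o(\rho_t)$. Now \eqref{eq:k2} follows from \eqref{eq:s1} and
  from $\|v_t(Y_t)-v_t\|\le C\chi_t|m(t)|$.

  \emph{Step 3: the energy.} We return to the noiseless pair, and write
  $x^*=x^{*kn}$, $p=p(t)$ and $\rho=|p|+1/n$. Note that $|p|=o(1)$. Since
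  $F(x^*)=0$, Taylor's formula, Lemma~\ref{le:hess}, \eqref{eq:p1} and
  \eqref{eq:s1} give
  \[
    U(x_t)-U(x^*)\ge\frac12\sum_j\lambda_jp_j^2-o(\rho^2).
  \]
  For the converse, let $v=\sum_jp_j\phi_j$ and $z=x^*+v(x^*)$. At the point
  $x^*+rv(x^*)$, $r\in[0,1]$, the interaction terms of the Hessian in the
  direction $v(x^*)$ are the squares of
  $v[x^*_i,x^*_l]/(1+rv[x^*_i,x^*_l])$. So this Hessian is $Q(v)+o(|p|^2)$, and
  $U(z)-U(x^*)=\frac12\sum_j\lambda_jp_j^2+o(\rho^2)$.

  Next, $U$ is convex on a convex set which contains $x^*$ and the trajectory
  on $[t-1,t]$. Differentiating, one checks that
  \[
    s\in[0,1]\mapsto
    s^2\|F(x_{t-1+s})\|^2+2s\bigl(U(x_{t-1+s})-U(x^*)\bigr)+\|u_{t-1+s}\|^2
  \]
  is non-increasing. Hence $\|F(x_t)\|\le\|u_{t-1}\|=O(\rho)$, by
  \eqref{eq:s2}. Also $\|x_t-z\|=o(\rho)$, by \eqref{eq:s1}. Now
  \eqref{eq:semi} gives $U(x_t)\le U(z)+o(\rho^2)$. We let $k\to\infty$, using
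  Lemma~\ref{le:energy}, and obtain \eqref{eq:k3}.
\end{proof}

\section{Cutoff phenomenon for the Dyson process}\label{se:cutoff}

\subsection{Small displacements are Gaussian shifts}

For $\alpha\in\R^J$, let $v=\sum_j\alpha_j\phi_j$ and
$H_\alpha=\frac12\sum_j\lambda_j\alpha_j^2=\frac12Q(v)$. The generator of
\eqref{eq:SDE} maps $\Phi(x)=\sum_i\sum_j\alpha_jf_j(x_i)$ to $-Z_n(x)$, where
\[
  Z_n(x)=\sum_iV'(x_i)v(x_i)-\frac\beta n\sum_{i<l}v[x_i,x_l]
  -\frac1n\sum_iv'(x_i).
\]
For $q>1$, we denote by
$\mathrm D_q(\Pi\mid P)=\frac1{q-1}\log\int(\frac{\dd\Pi}{\dd P})^q\dd P$ the
R\'enyi divergence. It is contracted by Markov kernels.

\begin{lemma}[Gaussian shift]\label{le:shift}
  Let $Y\sim P_n^\beta$, and let $P_{n,\alpha}$ be the law of $Y+v(Y)/n$. Then
  $\E\,\e^{sZ_n(Y)}\to\e^{s^2H_\alpha}$ for all $s\in\R$, and
  \[
    \dist(P_{n,\alpha}\mid P_n^\beta)\to\Psi(H_\alpha),\qquad
    \mathrm D_q(P_{n,\alpha}\mid P_n^\beta)\to qH_\alpha.
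  \]
\end{lemma}

\begin{proof}
  For large $n$, the map $y\mapsto y+v(y)/n$ is a diffeomorphism of $D_n$. Its
  inverse sends the pair $(P_{n,\alpha},P_n^\beta)$ to
  $(P_n^\beta,\e^{\ell_n}P_n^\beta)$, where, uniformly in $y$,
  \begin{align*}
    \ell_n(y)&=n^2\bigl(U(y)-U(y+v(y)/n)\bigr)+\sum_i\log(1+v'(y_i)/n)\\
    &=-Z_n(y)-\tfrac12Q_y(v(y))+O(1/n).
  \end{align*}
  The variable $Q_Y(v(Y))$ is bounded. It tends to $2H_\alpha$ in probability,
  because $L_Y\to\mu$. We have $\E\,\e^{\ell_n(Y)}=1$, and the same holds with
  $v$ replaced by $-sv$. This shows first that $\E\,\e^{sZ_n(Y)}$ is bounded
  for each $s$, and then, by uniform integrability, that it tends to
  $\e^{s^2H_\alpha}$. Hence $\ell_n(Y)$ converges to
  $\mathcal N(-H_\alpha,2H_\alpha)$, in law and with all exponential moments.
  This is the law of the corresponding log-likelihood ratio in \eqref{eq:Psi},
  and the remaining limits follow.
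\end{proof}

\subsection{Proofs of Theorem~\ref{th:main} and Corollary~\ref{co:point}}\label{ss:main}

\begin{proof}[Proof of Theorem~\ref{th:main}]
  By Proposition~\ref{pr:det} and \eqref{eq:k3}, $H_n(C_0\log n)\to0$ for some
  constant $C_0$. Both $H_n$ and $\dist(\Law(X_t)\mid P_n^\beta)$ are
  non-increasing in time. Arguing along subsequences, we may therefore assume
  that $t=t_n$ lies in $[2\delta\log n,\delta^{-1}\log n]$ for some $\delta$.
  We use the notation of Proposition~\ref{pr:key}. By \eqref{eq:k3}, we may also
  assume that one of the following holds:
  \begin{itemize}
  \item $H<\infty$ and $n\,m(t)\to\alpha$, in which case $H=H_\alpha$;
  \item $H=\infty$, $n|m(t)|\to\infty$ and $m(t)/|m(t)|\to\alpha$.
  \end{itemize}

  \emph{Lower bound.} The drift of $n\,\alpha\cdot p$ is $Z_n(Y_t)-Z_n(X_t)$.
  The estimate of this drift in \eqref{eq:p2} holds for every pair of
  configurations. With \eqref{eq:k2}, it gives in probability
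  \[
    Z_n(X_t)=Z_n(Y_t)+n\sum_j\lambda_j\alpha_jm_j(t)+o(n\rho_t).
  \]
  By Lemma~\ref{le:shift}, $Z_n(Y_t)$ converges in law to
  $\mathcal N(0,2H_\alpha)$. In the first case, $Z_n(X_t)$ converges in law to
  $\mathcal N(2H,2H)$. Contraction and lower semicontinuity then give
  $\liminf\dist\ge\Psi(H)$. In the second case, $Z_n(X_t)\to\infty$ in
  probability. So the two laws are asymptotically singular, and
  $\dist\to\Psi(\infty)$.

  \emph{Upper bound.} Let $H<\infty$, fix $h>0$, and put
  $\alpha'=\e^{h\Lambda}\alpha$. By \eqref{eq:k1}, $n\,m(t-h)\to\alpha'$. The
  vector $\tilde Y=Y_{t-h}+\frac1n\sum_j\alpha'_j\phi_j(Y_{t-h})$ has law
  $P_{n,\alpha'}$, and $n^2\E\|X_{t-h}-\tilde Y\|^2\to0$ by \eqref{eq:k2}. Let
  $\Pi_n$ be the law at time $h$ of the process started from $P_{n,\alpha'}$.
  Lemma~\ref{le:harnack} and the joint convexity of relative entropy give
  \[
    \Kul(\Law(X_t)\mid\Pi_n)\to0.
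  \]
  The same then holds for $\TV$ and $\Hel$. For these two distances, the
  triangle inequality, contraction and Lemma~\ref{le:shift} yield
  $\limsup\dist(\Law(X_t)\mid P_n^\beta)\le\Psi(H_{\alpha'})$.

  For $\Kul$, we apply the entropy inequality relative to $\Pi_n$ to the
  function $(q-1)\log\frac{\dd\Pi_n}{\dd P_n^\beta}$. It gives
  \[
    \Kul(\Law(X_t)\mid P_n^\beta)
    \le\frac q{q-1}\Kul(\Law(X_t)\mid\Pi_n)+\mathrm D_q(\Pi_n\mid P_n^\beta)
    \le qH_{\alpha'}+o(1).
  \]
  It remains to let $q\downarrow1$ and $h\downarrow0$.

  \emph{Wasserstein distance.} By \eqref{eq:k2}, the parallel coupling gives
  the upper bound $\sqrt n\,(|m(t)|+o(\rho_t))$. The vector $\E p(t)$ is the
  same for every coupling $(X',Y')$ of $\Law(X_t)$ and $P_n^\beta$. For any
  such coupling, both configurations lie in $B_{Cn^{-c}}$ with overwhelming
  probability. So \eqref{eq:p1} and Bessel's inequality give
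  \[
    |m(t)|-o(\rho_t)\le|\E p(t)|\le(1+o(1))\bigl(\E\|X'-Y'\|^2\bigr)^{1/2}.
  \]
  We conclude with \eqref{eq:k1}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{co:point}]
  We have seen that $c_n\le C_0\log n$ for large $n$. In the first case,
  $H_n(c_n)=1$ by continuity, see Lemma~\ref{le:energy}. Apply
  Proposition~\ref{pr:key} with $\delta$ small enough. By \eqref{eq:k3}, along
  a subsequence, $n\,m(c_n)\to\alpha$ with $H_\alpha=1$. By \eqref{eq:k1} and
  \eqref{eq:k3}, $H_n(c_n+s)\to\sum_jw_j\e^{-2\lambda_js}$ with
  $w_j=\lambda_j\alpha_j^2/2$, and Theorem~\ref{th:main} applies. This sum is
  at most $\e^{-2\lambda s}$ for $s\ge0$ and at least $\e^{-2\lambda s}$ for
  $s\le0$, whence the cutoff.

  In the second case, $H_n(\delta\log n-h)\le1$ for each $h$ and all large $n$.
  By \eqref{eq:k1} and \eqref{eq:k3},
  $\limsup H_n(\delta\log n)\le\e^{-2\lambda h}$. So $H_n(\delta\log n)\to0$.
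\end{proof}

\subsection{Proofs of Theorem~\ref{th:profile} and Corollary~\ref{co:worst}}\label{ss:profile}

\begin{lemma}[Amplitude of the slowest mode]\label{le:ampl}
  The limit $\cA(\nu)=\lim_{t\to\infty}\e^{\lambda t}\nu_t(f_1)$ exists, and
  \begin{equation}\label{eq:ampl}
    \lim_{t\to\infty}\bigl\|\e^{\lambda t}(T_{\nu_t}-\id)-\cA(\nu)\phi_1\bigr\|=0,
  \end{equation}
  both uniformly over the measures $\nu$ supported in $[-R,R]$. On this set
  $\cA$ is continuous, and strictly increasing for the stochastic order.
\end{lemma}

\begin{proof}
  Let $\nu,\nu'$ be supported in $[-R,R]$, and put $u_t=T_{\nu_t}-T_{\nu'_t}$
  and $p_1(t)=(\nu_t-\nu'_t)(f_1)$. Lemma~\ref{le:modes} and
  Proposition~\ref{pr:det} give
  \begin{equation}\label{eq:p1ode}
    |\dot p_1+\lambda p_1|\le C\e^{-ct}\|u_t\|_1.
  \end{equation}
  The contraction estimate which follows Lemma~\ref{le:hess}, and
  Lemma~\ref{le:squeeze} with $J=1$, pass to the limit of infinitely many
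  noiseless particles. So for all $\theta,\eta\in(0,1)$,
  \[
    \|u_t\|\le C_\theta\e^{-(\lambda-\theta)t},\qquad
    \|u_t-p_1(t)\phi_1\|^2\le3\eta\,p_1(t)^2+C_\eta\e^{-(\lambda_1+\lambda_2)t}.
  \]
  Take $\nu'=\mu$ and $\theta\le c/2$. By \eqref{eq:p1ode}, the derivative of
  $\e^{\lambda t}p_1(t)$ is $O(\e^{-ct/2})$. So the limit $\cA(\nu)$ exists
  uniformly, and it is continuous in $\nu$. Since $\lambda_2>\lambda_1$ and
  $\eta$ is arbitrary, \eqref{eq:ampl} follows.

  Now let $\nu\ne\nu'$ with $T_\nu\ge T_{\nu'}$, so that $u_t\ge0$ for all $t$.
  Equation \eqref{eq:MKV} with $f(x)=x$ gives
  $\partial_t\|u_t\|_1\ge-C\|u_t\|_1$, hence $u_t\ne0$. By
  Lemma~\ref{le:spec}(4), $\phi_1\ge c$ near $I$, so that
  $p_1(t)\ge c\|u_t\|_1>0$ for large $t$. Then \eqref{eq:p1ode} shows that
  $\log(\e^{\lambda t}p_1(t))$ has a finite limit. Thus $\cA(\nu)>\cA(\nu')$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:profile}]
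  Let $t=\log(n)/\lambda+s$. By \eqref{eq:ampl} and Taylor's formula,
  \[
    n\,m_j(t)=\cA(L_{x^n_0})\e^{-\lambda s}\mathbf 1_{j=1}+o(1).
  \]
  So $H_n(t)=\frac\lambda2\cA(L_{x^n_0})^2\e^{-2\lambda s}+o(1)$, by
  \eqref{eq:k3}. We apply Theorem~\ref{th:main} along subsequences on which
  $\cA(L_{x^n_0})$ converges. The estimate is uniform because the sequence
  $(x^n_0)$ is arbitrary. The claim for $\Was$ follows directly from
  Theorem~\ref{th:main} and \eqref{eq:ampl}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{co:worst}]
  By monotonicity, $\sup_{x\in S^n_R}|\cA(L_x)|=\cA_R$ for all $R>0$. This
  gives \eqref{eq:worst}, and hence the cutoff for $\dist$. The cutoff for
  $\Was$ follows from Theorem~\ref{th:main} and \eqref{eq:ampl}.

  Let $V$ be superquadratic, and let $T_*$ be as in Lemma~\ref{le:box}(2). Then
  $\nu_{T_*}$ is supported in $[-R_0-1,R_0+1]$, whatever $\nu$. Since
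  $\cA(\nu)=\e^{\lambda T_*}\cA(\nu_{T_*})$, we get $\cA_\infty<\infty$. The
  lower bound in \eqref{eq:worst} for $R=\infty$ follows by letting
  $R\to\infty$.

  For the upper bound, take any $X_0\in\overline D_n$ and $\nu=L_{X_0}$. By
  Lemma~\ref{le:approx}, with probability tending to one uniformly in $X_0$, we
  have $X_{T_*}\in S^n_{R_0+2}$ and $W_2(L_{X_{T_*}},\nu_{T_*})\le n^{-1/4}$.
  By uniform continuity, $|\cA(L_{X_{T_*}})|\le\e^{-\lambda T_*}\cA_\infty+o(1)$
  on this event. We conclude by the Markov property at time $T_*$, the
  convexity of $\TV$, and Theorem~\ref{th:profile}.
\end{proof}

\section{Spectral gap and logarithmic Sobolev inequality}\label{se:gap}

\begin{proof}[Proof of Theorem~\ref{th:gap}]
  \emph{Global contraction.} Fix $\theta\in(0,\lambda/2)$, and take $\eps$ from
  Lemma~\ref{le:hess} with $J=0$. By Lemma~\ref{le:box}(2) and
  Proposition~\ref{pr:det}, there is $T_0$ such that, for large $n$, every
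  noiseless trajectory lies in $B_{\eps/2}$ after time $T_0$. Fix $T>T_0$, and
  consider a parallel pair of solutions of \eqref{eq:SDE} with arbitrary
  deterministic initial conditions. By Lemma~\ref{le:approx}(1), both stay in
  $B_\eps$ on $[T_0,T]$ with probability $1-o(1)$, uniformly. With
  \eqref{eq:lip}, this gives
  \begin{equation}\label{eq:contr}
    \E\|u_T\|^2
    \le\bigl(\e^{2KT_0-2(\lambda-\theta)(T-T_0)}+o(1)\e^{2KT}\bigr)\|u_0\|^2
    \le\e^{-2(\lambda-2\theta)T}\|u_0\|^2\le\tfrac14\|u_0\|^2,
  \end{equation}
  provided that $T$, and then $n$, are large enough.

  \emph{Spectral gap.} By \eqref{eq:contr}, the semigroup at time $kT$
  multiplies Lipschitz constants by at most $\e^{-(\lambda-2\theta)kT}$. So the
  spectral measure of a centered Lipschitz function does not charge
  $[0,\lambda-2\theta)$. By density, the gap is at least $\lambda-2\theta$ for
  large $n$. Conversely, take $\Phi$ and $Z_n$ as in Lemma~\ref{le:shift}, with
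  $v=\phi_1$. By the spectral theorem, the gap is at most
  \[
    \frac{\E Z_n(Y)^2}{\E[\Phi(Y)Z_n(Y)]}
    =\frac{\E Z_n(Y)^2}{\E L_Y(\phi_1^2)}\longrightarrow\lambda.
  \]

  \emph{Logarithmic Sobolev inequality.} By approximation, we may assume that
  $\Pi$ is proportional to $\e^gP_n^\beta$ with $g\in C_c^\infty(\R^n)$. Write
  $\mathsf W=\Was(\Pi,P_n^\beta)$ and $\mathsf I=\Fis(\Pi\mid P_n^\beta)$. Let
  $X$ solve \eqref{eq:SDE} with $X_0\sim\Pi$. Let $X'$ have the same initial
  point and the same noise, with drift $F+\nabla g/n$. Then $X'$ is stationary,
  and $\partial_t|X-X'|\le K|X-X'|+|\nabla g(X')|/n$ by \eqref{eq:accr}. Hence
  \[
    \Was(\Pi,\Law(X_T))\le T\e^{KT}\sqrt{\mathsf I}/n.
  \]
  By \eqref{eq:contr}, $\Was(\Law(X_T),P_n^\beta)\le\mathsf W/2$. The triangle
  inequality gives $\mathsf W\le2T\e^{KT}\sqrt{\mathsf I}/n$. Finally, the
  Euclidean Hessian of $n^2U$ is at least $-nK$ on the convex set $D_n$. So the
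  HWI inequality \cite{OV,Cor} reads
  $\Kul(\Pi\mid P_n^\beta)\le\mathsf W\sqrt{\mathsf I}+\frac{nK}2\mathsf W^2$,
  and the right-hand side is at most $C\mathsf I/n$.
\end{proof}

\appendix

\section{Semi-convexity and comparison estimates}\label{ap:convex}

We use the notation of Section~\ref{se:spec}, and the following standard facts.
For every $\beta>0$ and every starting point in $\overline D_n$, equation
\eqref{eq:SDE} has a pathwise unique strong solution in $\overline D_n$, along
which the singular terms of the drift are locally integrable in time
\cite{CeL}. This is stated there for Lipschitz $V'$, and it extends by
localization since $xV'(x)$ is bounded below. In particular the collision
times, which exist for $\beta<1$, have zero Lebesgue measure. The process is
reversible for $P_n^\beta$, see \cite{ASZ,CL} for convex $V$, from which the
general case follows by Girsanov's theorem. These facts persist if a function
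of $C_c^\infty(\R^n)$ is added to $U$. Noiseless trajectories exist and are
unique from every point of $\overline D_n$, and lie in $D_n$ for $t>0$
\cite{Bre}.

Let $x,y\in D_n$ and $u=x-y$. We have
$\frac1{x_i-x_j}-\frac1{y_i-y_j}=-\frac{u_i-u_j}{(x_i-x_j)(y_i-y_j)}$. So for
every non-decreasing function $\psi$,
\begin{equation}\label{eq:accr}
  \sum_i\psi(u_i)\bigl(F_i(x)-F_i(y)\bigr)
  \le-\sum_i\psi(u_i)\bigl(V'(x_i)-V'(y_i)\bigr).
\end{equation}
With $\psi(u)=u$, we see that the difference of two solutions driven by the
same noise, or of two noiseless trajectories, satisfies
\begin{equation}\label{eq:lip}
  \|u_t\|\le\e^{K(t-s)}\|u_s\|,\qquad s\le t.
\end{equation}
With $\psi(u)=u_+$, we get a comparison principle: a noiseless trajectory which
starts below a path $y$ with $\dot y\ge F(y)$, coordinatewise, remains below
it. Finally $Q_x\ge-K\|\cdot\|^2$, so that
\begin{equation}\label{eq:semi}
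  U(x)\le U(z)+\langle F(x),z-x\rangle+\tfrac K2\|x-z\|^2,\qquad x,z\in D_n.
\end{equation}

The zeros $z_1<\dots<z_k$ of the Hermite polynomial of degree $k$ for the
weight $\e^{-z^2}$ satisfy $\sum_{j\ne i}(z_i-z_j)^{-1}=z_i$ and
$|z_i|<\sqrt{2k}$. With $\zeta_i=\frac12+\frac{z_i}{2\sqrt{2k}}$, we thus have
\begin{equation}\label{eq:hermite}
  0<\zeta_1<\dots<\zeta_k<1,\qquad \sum_{j\ne i}\frac1{\zeta_i-\zeta_j}\le4k.
\end{equation}
Fix $R_0>\max|a_\pm|$ such that $V''(x)>0$ and
$\mathrm{sign}(x)V'(x)\ge4\beta+1$ for $|x|\ge R_0$.

\begin{lemma}[Confinement]\label{le:box}\leavevmode
  \begin{enumerate}
  \item For $R\ge R_0$, a noiseless trajectory started in $S^n_R$ stays in
    $S^n_{R+1}$. Every constant trajectory lies in $S^n_{R_0+1}$.
  \item If $V$ is superquadratic, there is $T_*$, independent of $n$, after
    which every noiseless trajectory lies in $S^n_{R_0+1}$.
  \item If $Y\sim P_n^\beta$, then
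    $\E\sum_i(|Y_i|-R_0-1)_+^p\le2\,p!\,n^{1-p}$ for all integers $p\ge1$.
  \end{enumerate}
\end{lemma}

\begin{proof}
  By symmetry we only consider upper bounds. Take $k=n$ in \eqref{eq:hermite}.
  For $r\ge R_0$, we have $F_i(r+\zeta)\le4\beta-V'(r)\le-1$. Let $r_t$ solve
  $\dot r=4\beta-V'(r)$ until it reaches $R_0$, and then stay there. This takes
  a finite time, which is bounded uniformly in the starting point if $V$ is
  superquadratic. Comparison with $r_t+\zeta$ gives (1) and (2).

  For (3), let $w_i=(Y_i-R_0-\zeta_i)_+$. By \eqref{eq:accr},
  $\sum_iw_i^pF_i(Y)\le-\sum_iw_i^p$. The density of $P_n^\beta$ vanishes on
  $\partial D_n$, so an integration by parts gives
  $-\E\sum_iw_i^pF_i(Y)\le\frac pn\E\sum_iw_i^{p-1}$. We conclude by induction
  on $p$.
\end{proof}

\begin{lemma}[Noise, number of particles, and mean-field flow]\label{le:approx}
  Let $x$ be a noiseless trajectory with $n$ particles, started anywhere in
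  $\overline D_n$.
  \begin{enumerate}
  \item If $X$ solves \eqref{eq:SDE} with $X_0=x_0$, then for all even $p\ge2$
    and all $r,t>0$,
    \[
      \mathbb P\Bigl(\sup_{s\le t}\|X_s-x_s\|_\infty\ge r\Bigr)
      \le n\Bigl(\frac{\sqrt p\,\e^{(K+1)t}}{r\sqrt n}\Bigr)^p.
    \]
  \item If $y$ is a noiseless trajectory with $kn$ particles, then
    $\|x_t-y_t\|^2\le\e^{2Kt}(\|x_0-y_0\|^2+\beta t/n)$.
  \item If $x_0\in S^n_R$ and $L_{x_0}\to\nu$ as $n\to\infty$, then $L_{x_t}$
    converges for $W_2$, locally uniformly in $t$, to a solution $\nu_t$ of
    \eqref{eq:MKV} which depends only on $\nu$. The map $\nu\mapsto\nu_t$ is
    $\e^{Kt}$-Lipschitz for $W_2$, and it preserves the stochastic order.
  \end{enumerate}
\end{lemma}

\begin{proof}
  (1) Let $u=X-x$. By \eqref{eq:accr}, the drift of $\sum_iu_i^p$ is at most
  \[
    pK\sum_iu_i^p+\frac{p^2}n\sum_iu_i^{p-2}
    \le p(K+1)\sum_i\bigl(u_i^p+(p/n)^{p/2}\bigr).
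  \]
  So $\e^{-p(K+1)t}\sum_i(u_i^p+(p/n)^{p/2})$ is a non-negative
  supermartingale, and we apply the maximal inequality.

  (2) Repeat each coordinate of $x$ $k$ times, and compute
  $\partial_t\|y-x\|^2$ pair by pair, as for \eqref{eq:accr}. Pairs of indices
  from different blocks give non-positive terms. Each of the $n\binom k2$ pairs
  within a block gives $2\beta/(kn)^2$. Hence
  $\partial_t\|y-x\|^2\le2K\|y-x\|^2+\beta/n$.

  (3) Comparing the systems with $n$ and $n'$ particles to a system with $nn'$
  particles, we see from (2) that the trajectories form a Cauchy sequence in
  $L^2(\mu)$, whose limit depends only on $\nu$. We then pass to the limit in
  $\partial_tL_{x_t}(f)=\cF(L_{x_t},f)+O(1/n)$, in \eqref{eq:lip}, and in the
  comparison principle.
\end{proof}

\begin{lemma}[Energy]\label{le:energy}\leavevmode
  \begin{enumerate}
  \item Let $x^n\in D_n$ have uniformly bounded coordinates, and suppose that
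    $L_{x^n}\to\nu$. Then $\liminf U(x^n)\ge\cE(\nu)$. If moreover
    $\|F(x^n)\|$ is bounded, then $U(x^n)\to\cE(\nu)$.
  \item A noiseless trajectory started in $S^n_R$ satisfies
    $\int_{1/2}^\infty\|F(x_t)\|^2\dd t+\sup_{t\ge1}\|F(x_t)\|\le C$.
  \end{enumerate}
  In particular, $t\mapsto\cE(\nu_t)$ is non-increasing and Lipschitz on
  $[1,\infty)$.
\end{lemma}

\begin{proof}
  (1) The lower bound follows by truncating the logarithm. For the upper bound,
  assume that $\cE(\nu)<\infty$, and let $z^n_i$ be the average of $T_\nu$ over
  the $i$-th cell. Then $\|z^n-x^n\|\to0$, and Jensen's inequality for $-\log$
  gives $\limsup U(z^n)\le\cE(\nu)$. We conclude with \eqref{eq:semi}.

  (2) Let $z$ be the vector of cell averages of $\id$, so that $U(z)\le C$. By
  \eqref{eq:semi} and Lemma~\ref{le:box},
  $\frac12\partial_t\|x_t-z\|^2\le C-U(x_t)$. Since
  $\partial_tU(x_t)=-\|F(x_t)\|^2\le0$, integration over $[0,1/2]$ gives
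  $U(x_{1/2})\le C$. As $U\ge-C$ on $S^n_{R+1}$, the integral is bounded. The
  supremum is then bounded too, because $\e^{-Kt}\|F(x_t)\|$ is non-increasing
  by \eqref{eq:lip}.
\end{proof}

\begin{lemma}[Regularization]\label{le:harnack}
  Let $X^x$ denote the solution of \eqref{eq:SDE} started from $x$. For all
  $x,y\in\overline D_n$ and $h>0$,
  \[
    \Kul\bigl(\Law(X^x_h)\mid\Law(X^y_h)\bigr)
    \le\frac{(1+Kh)^2}{4h}\,n^2\|x-y\|^2.
  \]
\end{lemma}

\begin{proof}
  Let $X=X^x$ and $b=(K+1/h)|x-y|$. Let $\tilde X$ start from $y$, with the same
  noise and with the additional drift $b(X-\tilde X)/|X-\tilde X|$ until it
  meets $X$. After that, set $\tilde X=X$. The additional drift is locally
  Lipschitz before the meeting time, so the pair is well defined by \cite{Cep}.
  By \eqref{eq:accr}, $\partial_t|X-\tilde X|\le K|X-\tilde X|-b$ before the
  meeting time, and therefore $\tilde X_h=X_h$. By Girsanov's theorem,
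  $\tilde X$ has the law of $X^y$ on $[0,h]$ under a probability measure
  $\mathbb Q$ with $\Kul(\mathbb P\mid\mathbb Q)\le nb^2h/4$. The claim follows
  by contraction.
\end{proof}

\end{document}
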